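\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[bottom=3.5cm,top=3cm,left=3cm,right=3cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\varn}{\mathcal{N}}
\newcommand{\sing}{\mathcal{S}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\err}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fp}{\lfloor p\rfloor}
\newcommand{\step}[1]{\textit{Step #1.}}
\renewcommand{\epsilon}{\varepsilon}
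\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{Quantitative regularity for $p$-minimizing maps\\ through an entropy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Vedovato's theorem that the quantitative singular strata of a $p$-energy minimizing map are rectifiable and have bounded Minkowski content. No Reifenberg-type theorem and no inductive covering is used. We put a probability measure on a stratum, let it evolve by the heat equation, and show that a suitable entropy is monotone up to an error controlled by the $p$-energy. The Minkowski bound follows at once. Rectifiability follows by applying the same inequality to a linearly stretched copy of the stratum. The argument only requires stationarity and gives an explicit constant.
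\end{abstract}

\tableofcontents

\section{Introduction}
This article concerns the singularities of a map $u$, from a domain of $\R^m$ to a closed Riemannian manifold $\varn$, which minimizes the $p$-energy
\[
\mathcal{E}_p(u)\doteq\int|\nabla u|^p .
\]
The stratum $\sing^k_{\eta,r}(u)$ consists of the points around which, at all scales above $r$, the map stays $\eta$-far from being invariant in $k+1$ directions. We give a new proof of the two assertions of the main theorem of \cite{Ved19}:
\begin{enumerate}
\item If the energy is at most $\Lambda$, the $r$-neighborhood of $\sing^k_{\eta,r}(u)$ has volume at most $C(m,p,\Lambda,\eta)\,r^{m-k}$.
\item The set $\sing^k_\eta(u)=\bigcap_{r>0}\sing^k_{\eta,r}(u)$ is $k$-rectifiable.
\end{enumerate}
Both pass to the singular set, with $k=m-\fp-1$. They were reached in the following stages.
\begin{itemize}
\item The bound $m-\fp-1$ on the Hausdorff dimension of the singular set is due to Schoen and Uhlenbeck \cite{SU82} for $p=2$, and to Hardt and Lin \cite{HL87} for general $p$.
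\item Cheeger and Naber \cite{CN13} introduced the quantitative strata for $p=2$, and proved the volume bound with an arbitrarily small loss in the exponent. Naber, Valtorta and Veronelli \cite{NVV19} did the same for general $p$.
\item For $p=2$, Naber and Valtorta \cite{NV17} removed the loss and proved rectifiability. Their proof has three parts: an estimate on Jones' numbers, discrete and rectifiable Reifenberg theorems, and an inductive covering argument. They simplified the covering in \cite{NV18}. Other forms of the Reifenberg step are in \cite{AT15,Mis18,ENV25}, and \cite{DV26} is a recent survey.
\item Vedovato \cite{Ved19} carried out this program for general $p$.
\end{itemize}
We keep the first of the three parts, in a pointwise form which we prove from scratch, and replace the other two by a computation with the heat equation. For the two assertions above we assume only the monotonicity formula and textbook measure theory.

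\subsection{Definitions and notation}
The setting is that of the main theorem of \cite{Ved19}. We fix $1<p<m$, an open set $\Omega\subset\R^m$ containing $B_2(0)$, and a closed smooth manifold $\varn$, isometrically embedded in a Euclidean space. Throughout,
\[
n\doteq m+2-p\in(2,m+1).
\]
The letter $C$ denotes a constant depending only on $m$, which may change from line to line.

A map $u\in W^{1,p}(\Omega,\varn)$ is \textbf{$p$-minimizing} if no compactly supported modification, with values in $\varn$, has smaller energy. We call it \textbf{stationary} if
\begin{equation}\label{eq:stationary}
\int_\Omega|\nabla u|^{p-2}\sum_{i,j}\big(|\nabla u|^2\delta_{ij}-p\langle\partial_iu,\partial_ju\rangle\big)\,\partial_iX^j=0
\qquad\text{for all }X\in C_c^\infty(\Omega,\R^m).
\end{equation}
This is the Euler--Lagrange equation for variations of the domain, so minimizers are stationary. Integrands containing $|\nabla u|^{p-2}$ are set to zero where $\nabla u=0$. The \textbf{singular set} $\sing(u)$ is the complement of the largest open set where $u$ is continuous.

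We write $\nabla_vu$ for the derivative along a vector $v$. For a linear subspace $L$ we put $|\nabla_Lu|^2=\sum_i|\nabla_{v_i}u|^2$, where $\{v_i\}$ is an orthonormal basis of $L$. The $r$-neighborhood of a set $S$ is $B_r(S)$. The Hausdorff measure $\haus^k$ is defined through the sums $\sum_i(\diam U_i)^k$, with no normalizing factor. A set is \textbf{$k$-rectifiable} if countably many Lipschitz graphs over $k$-planes cover it up to an $\haus^k$-null set.

\subsection{Tools and references: an overview}
\paragraph{Approximating planes.} In each ball centered on a stratum, the map selects a $k$-plane. The squared distance of a point $x$ from this plane is bounded by a piece of the monotonicity formula at $x$, and these pieces have a bounded sum over all scales (Proposition~\ref{prop:planes}). The idea is that of the $L^2$ best approximation theorem of \cite[Section 7]{NV17}, adapted to general $p$ in \cite{Ved19}. This is all we use about the map.

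\paragraph{Entropy.} Given a measure $\mu$, let $\Theta(y,t)$ be its $k$-dimensional Gaussian density at the point $y$ and at scale $\sqrt t$. We study
\[
\psi=-\log\Theta-\tfrac t2|\nabla\log\Theta|^2 .
\]
For Lebesgue measure on an $\ell$-plane, $\psi=\frac{\ell-k}{2}\log\frac1t+\text{const}$. So $\psi$ grows at small scales when the dimension exceeds $k$. We show that in general its rate of growth is at most the mean square distance of $\mu$ from a $k$-plane. On a stratum the average of $\psi$ therefore stays bounded, and this is the volume estimate.

The underlying identity is the Bochner formula for the derivative of Fisher information \cite{BE85,Vil00}. Related combinations of entropy and Fisher information appear in \cite{Per02,Ni04}. Reading the dimension of a measure from its Gaussian smoothings is a known idea \cite{GS07,WV11}, and so is following the covariance of its Gaussian tilts, as in Eldan's stochastic localization \cite{Eld13}. The closest use of such tools in geometric measure theory that we know is by De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR26}. They control Fisher information and entropy along the heat flow for measures satisfying a first-order PDE.

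\paragraph{Stretching.} A stopping-time form of the entropy inequality gives a lower density bound on half of the measure. We apply it after stretching a very flat piece of the stratum in the normal directions. A steep chord would then make the density too small, so half of the piece lies on a Lipschitz graph. Ruling out steep chords by comparing masses is reminiscent of the Marstrand--Mattila criterion \cite[Chapter 16]{Mat95}, which we do not use. Gaussian averages and anisotropic rescalings are also combined, in a different way, in Pigati's proof of Preiss's theorem \cite{Pig26}.

\section{Preliminaries}
The normalized energy of $u$ is $\theta(x,r)\doteq r^{p-m}\int_{B_r(x)}|\nabla u|^p$. We recall its classical monotonicity.

\begin{theorem}[Monotonicity formula]
If $u$ is stationary, $x\in B_1(0)$ and $0<s<r\le1$, then
\begin{equation}\label{eq:MF}\tag{MF}
\theta(x,r)-\theta(x,s)=p\int_{B_r(x)\setminus B_s(x)}\frac{|\nabla u|^{p-2}\,|\nabla_{\xi-x}u|^2}{|\xi-x|^{n}}\,d\xi .
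\end{equation}
In particular $\theta(x,r)\le\mathcal{E}_p(u)$.
\end{theorem}

\begin{proof}
Insert $X(\xi)=\phi(|\xi-x|)(\xi-x)$ in \eqref{eq:stationary} and let $\phi$ tend to $\one_{[0,r]}$. For almost every $r$ this gives $\partial_r\theta(x,r)=p\,r^{-n}\int_{\partial B_r(x)}|\nabla u|^{p-2}|\nabla_{\xi-x}u|^2$. Now integrate in $r$.
\end{proof}

The next two facts serve only to pass from the strata to the singular set. They play no role in the proof of the main theorem.

\begin{theorem}[\cite{HL87,Luc88}]\label{thm:classical}
\leavevmode
\begin{enumerate}[(i)]
\item There is $\epsilon_0(m,p,\varn)>0$ such that a $p$-minimizing map on $B_r(x)$ with $\theta(x,r)<\epsilon_0$ is continuous near $x$.
\item A sequence of $p$-minimizing maps $B_1(0)\to\varn$ with bounded energies has a subsequence which converges strongly in $W^{1,p}_{\mathrm{loc}}(B_1(0))$.
\end{enumerate}
\end{theorem}

\section{Quantitative stratifications}
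\begin{definition}[Quantitative strata]
For $k\in\{0,\dots,m\}$, $\eta>0$ and $r\ge0$, the stratum $\sing^k_{\eta,r}(u)$ is the set of $x\in B_1(0)$ such that
\begin{equation}\label{eq:stratum}
s^{p-m}\int_{B_s(x)}|\nabla_Lu|^p\ge\eta
\end{equation}
for every $(k+1)$-dimensional linear subspace $L$ and every $s>0$ with $r\le s\le1$. We put $\sing^k_\eta(u)\doteq\sing^k_{\eta,0}(u)$.
\end{definition}

These sets are relatively closed in $B_1(0)$ and increase with $r$. In \cite{Ved19}, condition \eqref{eq:stratum} is also imposed for the admissible radii $s>1$, which can only make the strata smaller.

\begin{proposition}[Singular set and strata]\label{prop:sing}
There is $\eta(m,p,\varn,\Lambda)>0$ such that $\sing(u)\cap B_1(0)\subset\sing^{m-\fp-1}_\eta(u)$ for every $p$-minimizing map $u$ with $\mathcal{E}_p(u)\le\Lambda$.
\end{proposition}

\begin{proof}
Suppose not. After rescaling and rotating, we find a subspace $L$ of dimension $m-\fp$ and minimizers $u_i$ on $B_1(0)$, singular at $0$, with $\int_{B_1(0)}|\nabla_Lu_i|^p\to0$. Their energies are at most $\Lambda$ by \eqref{eq:MF}. By Theorem~\ref{thm:classical}, a subsequence converges to a map $w$ with $\nabla_Lw=0$ and $\theta[w](0,s)\ge\epsilon_0$ for all $s<1$. Near the origin $|\nabla w|^p$ is an integrable function $g$ of the $\fp$ variables in $L^\perp$. Hence
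\[
\theta[w](0,s)\le Cs^{p-\fp}\int_{L^\perp\cap B_s(0)}g\longrightarrow0\qquad\text{as }s\to0,
\]
a contradiction.
\end{proof}

\subsection{Statement of the results}
\begin{theorem}[Singular strata]\label{thm:main}
Let $u\in W^{1,p}(\Omega,\varn)$ be $p$-minimizing, or just stationary, with $\mathcal{E}_p(u)\le\Lambda$. Let $\eta>0$ and $0\le k\le m$. Then for every $r>0$
\begin{equation}\label{eq:main}
\vol\big(B_r(\sing^k_{\eta,r}(u))\cap B_1(0)\big)\le
\exp\Big(C\big(1+(\Lambda/\eta)^{\max\{1,2/p\}}\big)\Big)\,r^{m-k},
\end{equation}
where $C$ depends only on $m$. Moreover, $\sing^k_\eta(u)$ is $k$-rectifiable.
\end{theorem}

In \cite{Ved19} the estimate is stated for $\sing^k_{\eta,\delta_0r}(u)$ with some $\delta_0>0$; here $\delta_0=1$. Together with Proposition~\ref{prop:sing}, the theorem gives the following.

\begin{corollary}[Singular set]
If $u$ is $p$-minimizing with $\mathcal{E}_p(u)\le\Lambda$, then $\sing(u)\cap B_1(0)$ is $(m-\fp-1)$-rectifiable, and for every $r>0$
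\[
\vol\big(B_r(\sing(u)\cap B_1(0))\cap B_1(0)\big)\le C(m,p,\varn,\Lambda)\,r^{\fp+1}.
\]
\end{corollary}

Theorem~\ref{thm:main} is trivial for $k=m$, and \eqref{eq:main} is trivial for $r>1$. From now on $0\le k<m$.

\section{Approximating planes}
We isolate the property of the strata on which the rest of the article depends.

\begin{definition}[Flat sets]
Let $D\ge0$ and $0\le r_0\le1$. A set $S\subset\R^m$ is \textbf{$(k,D)$-flat above scale $r_0$} if there are measures $\sigma_x$ on $(0,\infty)$, of total mass at most $D$ and depending in a Borel way on $x\in S$, with the following property. For every $z\in S$ and every $r>0$ with $r_0\le r\le1$, there is an affine $k$-plane $V(z,r)$ such that
\begin{equation}\label{eq:flat}\tag{F}
\dist(x,V(z,r))^2\le r^2\int_{(0,\,r+|x-z|]}\Big(\frac sr\Big)^{n}\,d\sigma_x(s)\qquad\text{for all }x\in S.
\end{equation}
When $r_0=0$ we say that $S$ is \textbf{$(k,D)$-flat}.
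\end{definition}

\begin{proposition}[The strata are flat]\label{prop:planes}
If $u$ is stationary with $\mathcal{E}_p(u)\le\Lambda$, then $\sing^k_{\eta,r_0}(u)$ is $(k,D)$-flat above scale $r_0$, with $D=2m(\Lambda/\eta)^{\max\{1,2/p\}}$.
\end{proposition}

\begin{proof}
Put $\eta'\doteq\Lambda(\eta/\Lambda)^{\max\{1,2/p\}}$. For $x\in B_1(0)$ and Borel $I\subset(0,\infty)$, define
\[
\sigma_x(I)\doteq\frac m{\eta'}\int_{\{\xi\in B_2(0)\,:\,|\xi-x|\in I\}}\frac{|\nabla u|^{p-2}\,|\nabla_{\xi-x}u|^2}{|\xi-x|^{n}}\,d\xi .
\]
The integral over $B_1(x)$ is at most $\Lambda$ by \eqref{eq:MF}. Outside $B_1(x)$ the integrand is at most $|\nabla u|^p$. So $\sigma_x$ has mass at most $2m\Lambda/\eta'=D$.

Fix $z$ in the stratum and a positive $r\in[r_0,1]$. Consider
\[
q(x)\doteq r^{p-m}\int_{B_r(z)}|\nabla u|^{p-2}|\nabla_{\xi-x}u|^2\,d\xi,\qquad
q_0(v)\doteq r^{p-m}\int_{B_r(z)}|\nabla u|^{p-2}|\nabla_vu|^2\,d\xi .
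\]
The function $q$ is a nonnegative polynomial of degree at most two, with quadratic part $q_0$. Thus it has a minimum point $c$, and $q(x)=q(c)+q_0(x-c)\ge q_0(x-c)$.

Let $\kappa_1\le\dots\le\kappa_m$ be the eigenvalues of $q_0$, with orthonormal eigenvectors $v_1,\dots,v_m$. Let $L$ be the span of $v_1,\dots,v_{k+1}$, and set
\[
J\doteq\kappa_1+\dots+\kappa_{k+1}=r^{p-m}\int_{B_r(z)}|\nabla u|^{p-2}|\nabla_Lu|^2 .
\]
If $p\ge2$, then \eqref{eq:stratum} gives $J\ge\eta$, because $|\nabla_Lu|\le|\nabla u|$. If $p<2$, then \eqref{eq:stratum} and H\"older's inequality give $\eta\le J^{p/2}\theta(z,r)^{1-p/2}\le J^{p/2}\Lambda^{1-p/2}$. In both cases $J\ge\eta'$, so $\kappa_{k+1}\ge\eta'/m$. The plane $V(z,r)\doteq c+\operatorname{span}\{v_1,\dots,v_k\}$ therefore satisfies
\[
\dist(x,V(z,r))^2\le\frac m{\eta'}\,q_0(x-c)\le\frac m{\eta'}\,q(x)\le r^{2-n}\int_{(0,\,r+|x-z|]}s^n\,d\sigma_x(s).
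\]
The last step uses $B_r(z)\subset B_2(0)\cap B_{r+|x-z|}(x)$ and $p-m=2-n$.
\end{proof}

\begin{lemma}\label{lem:elementary}
Let $S$ be $(k,D)$-flat.
\begin{enumerate}[(a)]
\item If $x,z\in S$ and $|x-z|\le r\le1$, then $\dist(x,V(z,r))\le(2^nD)^{1/2}\,r$.
\item If $E\subset S$ and $\diam E\le\rho\le1$, with $\rho>0$, then $\rho^{-1}E$ is $(k,D')$-flat, where $D'=\sup_{x\in E}\sigma_x((0,2\rho])$.
\item If $T$ is linear and $|v|\le|Tv|\le K|v|$ for all $v$, then $TS$ is $(k,K^2D)$-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eq:flat}. For (b), note that \eqref{eq:flat} is scale invariant, and that for $x,z\in E$ and $r\le\rho$ it involves only the restriction of $\sigma_x$ to $(0,2\rho]$. For (c), use the planes $TV(z,r)$ and the measures $K^2\sigma_x$. Indeed $\dist(Tx,TV)\le K\dist(x,V)$ and $|x-z|\le|Tx-Tz|$.
\end{proof}

\section{The entropy inequality}\label{sec:entropy}
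Let $\mu$ be a compactly supported probability measure on $\R^m$, and let $\Gamma_t(y)=(2\pi t)^{-m/2}e^{-|y|^2/2t}$. For $t>0$ we set
\[
f(y,t)\doteq(\Gamma_t*\mu)(y),\qquad
\Theta(y,t)\doteq t^{-k/2}\int e^{-|x-y|^2/2t}\,d\mu(x)=(2\pi)^{m/2}\,t^{(m-k)/2}f(y,t).
\]
Thus $\partial_tf=\frac12\Delta f$. Consider the probability measure
\[
d\mu_{y,t}(x)\doteq\frac{\Gamma_t(y-x)}{f(y,t)}\,d\mu(x).
\]
We denote its center of mass by $a=a(y,t)$, and its covariance matrix by $tQ=tQ(y,t)$. Differentiating $v\doteq\log f$ twice in $y$ gives
\begin{equation}\label{eq:moments}
t\nabla v=a-y,\qquad t\nabla^2v=Q-I .
\end{equation}
Our basic quantity is
\[
\psi(y,t)\doteq-\log\Theta-\frac t2|\nabla v|^2=-\log\Theta(y,t)-\frac{|a-y|^2}{2t}.
\]
For $t$ in a compact subset of $(0,\infty)$, the function $\psi$ and its derivatives grow at most polynomially in $y$, while $f$ and its derivatives have Gaussian decay. This justifies the differentiations under the integral sign and the integrations by parts below.

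\begin{lemma}[Lower bounds for $\psi$]
For all $y$ and $t$,
\begin{align}
\psi(y,t)&\ge-\log\sup_{\R^m}\Theta(\cdot,t),\label{eq:low1}\\
\psi(y,t)&\ge\log\frac{\Theta(y,t)}{2^k\,\Theta(y,2t)^2}.\label{eq:low2}
\end{align}
\end{lemma}

\begin{proof}
We have $\int\big(|x-y|^2-|x-a|^2\big)\,d\mu_{y,t}(x)=|a-y|^2$. So, by Jensen's inequality,
\begin{align*}
\frac{\Theta(a,t)}{\Theta(y,t)}&=\int e^{(|x-y|^2-|x-a|^2)/2t}\,d\mu_{y,t}(x)\ge e^{|a-y|^2/2t},\\
\frac{2^{k/2}\,\Theta(y,2t)}{\Theta(y,t)}&=\int e^{|x-y|^2/4t}\,d\mu_{y,t}(x)\ge e^{|a-y|^2/4t}.
\end{align*}
The first line gives \eqref{eq:low1}, and the square of the second gives \eqref{eq:low2}.
\end{proof}

\begin{lemma}[Evolution of $\psi$]
With $|\cdot|$ denoting the Hilbert--Schmidt norm,
\begin{equation}\label{eq:bochner}
\big(\partial_t-\tfrac12\Delta\big)(f\psi)=\frac f{2t}\big(|Q-I|^2-(m-k)\big).
\end{equation}
\end{lemma}

\begin{proof}
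The left hand side is $f\LL\psi$, where $\LL\doteq\partial_t-\frac12\Delta-\nabla v\cdot\nabla$. From $\partial_tv=\frac12\Delta v+\frac12|\nabla v|^2$ we get
\[
\LL v=-\tfrac12|\nabla v|^2,\qquad\LL(\partial_iv)=0,\qquad\LL|\nabla v|^2=-|\nabla^2v|^2 .
\]
Up to an additive constant, $\psi=-v-\frac t2|\nabla v|^2-\frac{m-k}2\log t$. Hence $\LL\psi=\frac t2|\nabla^2v|^2-\frac{m-k}{2t}$, and we conclude by \eqref{eq:moments}.
\end{proof}

Let $\err(t)\ge0$ be the integral over $\R^m$ of the negative part of \eqref{eq:bochner}. If $0<s<t$ and $g\colon\R^m\to[0,1]$ is measurable, then
\begin{equation}\label{eq:duhamel}
\int(f\psi)(\cdot,s)\,(\Gamma_{t-s}*g)\,dy\le\int(f\psi)(\cdot,t)\,g\,dy+\int_s^t\err(\tau)\,d\tau .
\end{equation}
Indeed, $h(\cdot,\tau)=\Gamma_{t-\tau}*g$ solves the backward heat equation and takes values in $[0,1]$. So $\frac d{d\tau}\int f\psi h=\int h\,(\partial_\tau-\frac12\Delta)(f\psi)\ge-\err(\tau)$ for $\tau<t$.

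Flatness bounds the right hand side of \eqref{eq:duhamel}.

\begin{proposition}[Entropy inequality]\label{prop:entropy}
Let $S$ be $(k,D)$-flat above scale $r_0$, with $\diam S\le2$, and let $\supp\mu\subset S$. Then
\[
\int(f\psi)(\cdot,1)\,dy\le C\qquad\text{and}\qquad\int_{r_0^2}^1\err(t)\,dt\le CD .
\]
\end{proposition}

\begin{proof}
For every $x\in\supp\mu$ we have $\psi(y,1)\le-\log\Theta(y,1)\le\frac12(|y-x|+2)^2$. Integrating against $\Gamma_1(y-x)\,dy\,d\mu(x)$ gives the first bound.

For the second, fix $y$ and $t\in(r_0^2,1]$. Let $z$ be a point of $\supp\mu$ nearest to $y$, so that $|x-z|\le2|x-y|$ for all $x\in\supp\mu$. Let $e_1,\dots,e_{m-k}$ be orthonormal vectors normal to $V=V(z,\sqrt t)$. A variance is at most the second moment about any point, so
\[
\sum_i\langle Qe_i,e_i\rangle\le\frac1t\int\dist(x,V)^2\,d\mu_{y,t}(x).
\]
Consequently
\[
|Q-I|^2\ge\sum_i\big(1-\langle Qe_i,e_i\rangle\big)^2\ge(m-k)-\frac2t\int\dist(x,V)^2\,d\mu_{y,t}(x).
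\]
By \eqref{eq:flat}, the negative part of \eqref{eq:bochner} at $(y,t)$ is therefore at most
\[
\frac1t\int\Gamma_t(y-x)\int_{(0,\,\sqrt t+2|x-y|]}\Big(\frac s{\sqrt t}\Big)^n\,d\sigma_x(s)\,d\mu(x).
\]
The plane no longer appears. Integrate in $y$ and $t$, and substitute $y=x+\sqrt t\,\zeta$. For every $s>0$ and $R\ge1$,
\[
\int_{\{t\,:\,s\le R\sqrt t\}}\Big(\frac s{\sqrt t}\Big)^n\frac{dt}t=\frac2n\,R^n\le R^{m+1}.
\]
Taking $R=1+2|\zeta|$ and using Tonelli's theorem, we obtain
\[
\int_{r_0^2}^1\err(t)\,dt\le D\int(1+2|\zeta|)^{m+1}\,\Gamma_1(\zeta)\,d\zeta=CD.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}
The strata have diameter at most $2$, and they are flat by Proposition~\ref{prop:planes}. So Theorem~\ref{thm:main} follows from Theorems~\ref{thm:volume} and~\ref{thm:rect} below, which concern arbitrary flat sets.

\subsection{Volume estimate}
\begin{theorem}\label{thm:volume}
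Let $0<r\le1$, and let $S$ be $(k,D)$-flat above scale $r$, with $\diam S\le2$. Then $S$ contains at most $e^{C(1+D)}r^{-k}$ points at mutual distances at least $r$. In particular, $\vol(B_r(S))\le e^{C(1+D)}r^{m-k}$.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_N$ be such points, and take $\mu=\frac1N\sum_i\delta_{x_i}$. Since the balls $B_{r/2}(x_i)$ are disjoint, $\sum_ie^{-|x_i-y|^2/2r^2}\le C$ for every $y$. That is, $\Theta(\cdot,r^2)\le C/(Nr^k)$. We now use \eqref{eq:low1}, then \eqref{eq:duhamel} with $g=1$, and then Proposition~\ref{prop:entropy}:
\[
\log\frac{Nr^k}C\le\int(f\psi)(\cdot,r^2)\,dy\le\int(f\psi)(\cdot,1)\,dy+\int_{r^2}^1\err(t)\,dt\le C(1+D).
\]
This bounds $N$. If the family is maximal, the balls $B_{2r}(x_i)$ cover $B_r(S)$, and the volume bound follows.
\end{proof}

This proves \eqref{eq:main}. If $S$ is $(k,D)$-flat with $\diam S\le2$, letting $r\to0$ gives $\haus^k(S)\le e^{C(1+D)}$. By Lemma~\ref{lem:elementary}(b), there is then a constant $M=M(m)\ge1$ such that every $(k,1)$-flat set $E$ with $\diam E\le1$ satisfies
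\begin{equation}\label{eq:upper}
\haus^k(E\cap B_r(y))\le\tfrac12Mr^k\qquad\text{for all }y\in\R^m,\ r>0 .
\end{equation}
We fix this $M$ for the rest of the article.

\subsection{Rectifiability}
\begin{theorem}\label{thm:rect}
Every $(k,D)$-flat Borel set $S$ with $\diam S\le2$ is $k$-rectifiable.
\end{theorem}

We first extract a lower density bound from the entropy inequality.

\begin{lemma}[Lower density]\label{lem:density}
There is $\epsilon=\epsilon(m)>0$ with the following property. Let $\mu$ be a probability measure whose support is $(k,1)$-flat and has diameter at most $2$. Suppose that $\mu(B_r(y))\le Mr^k$ for all $y$ and $r$. Then there is a Borel set $A\subset\supp\mu$ with $\mu(A)\ge\frac12$ such that
\[
\mu(B_r(x))\ge\epsilon r^k\qquad\text{for all }x\in A,\ 0<r\le1 .
\]
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:entropy}. The growth assumption gives
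\[
\Theta(y,t)=t^{-k/2}\int_0^\infty\mu\big(B_{s\sqrt t}(y)\big)\,s\,e^{-s^2/2}\,ds\le C,
\]
so $\psi\ge-C$ by \eqref{eq:low1}. Let $t_j\doteq4^{-j}$. For a number $\lambda>0$ to be chosen, define the closed sets
\[
U_j\doteq\{y:\psi(y,t_j)\le\lambda\},\qquad
A_0\doteq\{x\in\supp\mu:\dist(x,U_j)\le2^{-j}\text{ for all }j\ge0\}.
\]

\step{1} \emph{For a suitable $\lambda=\lambda(m)$ we have $\mu(A_0)\ge\frac12$.}
This is an optional stopping argument, written with convolutions. Define $h_j\colon\R^m\to[0,1]$ by
\[
h_0\doteq1,\qquad h_{j+1}\doteq\Gamma_{t_j-t_{j+1}}*(\one_{U_j}h_j),
\]
and set
\[
b_j\doteq\int f(\cdot,t_j)\,h_j\,dy=\int\Gamma_{t_j}*h_j\,d\mu,\qquad
I_j\doteq\int(f\psi)(\cdot,t_j)\,h_j\,dy .
\]
Then $b_0=1$ and $b_j-b_{j+1}=\int_{\R^m\setminus U_j}f(\cdot,t_j)\,h_j\,dy$. Since $\psi(\cdot,t_j)>\lambda$ outside $U_j$, inequality \eqref{eq:duhamel} with $g=\one_{U_j}h_j$ gives
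\[
I_{j+1}\le I_j-\lambda(b_j-b_{j+1})+\int_{t_{j+1}}^{t_j}\err(t)\,dt .
\]
Sum over $j$, using Proposition~\ref{prop:entropy} and $I_j\ge-C$. We get $1-b_j\le C/\lambda$ for all $j$.

On the other hand,
\[
\Gamma_{t_{j+1}}*h_{j+1}=\Gamma_{t_j}*(\one_{U_j}h_j)\le\min\{\Gamma_{t_j}*h_j,\ \Gamma_{t_j}*\one_{U_j}\}.
\]
So the functions $\Gamma_{t_j}*h_j\le1$ decrease with $j$. At each point of $\supp\mu\setminus A_0$ their limit is at most $1-c_0$, where $c_0=\int_{B_1(0)}\Gamma_1$. Therefore $c_0(1-\mu(A_0))\le1-\lim_jb_j\le C/\lambda$, and it suffices to take $\lambda$ large.

\step{2} \emph{The Gaussian density is bounded below almost everywhere on $A_0$.}
Let $x\in A_0$, $j\ge0$ and $t=t_j$. Pick $y\in U_j$ with $|x-y|\le\sqrt t$. For every $\xi$ we have $|\xi-y|^2\le2|\xi-x|^2+2t$, and the same with $x$ and $y$ exchanged. Hence
\[
\Theta(x,t/4)\le C\,\Theta(y,t),\qquad\Theta(y,2t)\le C\,\Theta(x,4t).
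\]
Also $\Theta(y,t)\le2^ke^\lambda\,\Theta(y,2t)^2$, by \eqref{eq:low2}. Thus, for some $H=H(m)$,
\[
H\,\Theta(x,t_{j+1})\le\big(H\,\Theta(x,t_{j-1})\big)^2\qquad\text{for all }j\ge0 .
\]
Suppose that $H\,\Theta(x,t_i)\le\frac12$ for some $i\ge0$. Then $H\,\Theta(x,t_{i+2l})\le2^{-2^l}$ for all $l\ge0$. Since $\mu(B_{2^{-j}}(x))\le2\,\Theta(x,t_j)$, this forces $\liminf_{r\to0}r^{-m}\mu(B_r(x))=0$. For any Radon measure on $\R^m$, such points form a null set, by differentiation of measures \cite[Chapter 2]{Mat95}. Removing them from $A_0$, we get a Borel set $A$ with $\mu(A)\ge\frac12$ and
\[
\Theta(x,t_j)\ge\frac1{2H}\qquad\text{for all }x\in A,\ j\ge0 .
\]

\step{3} \emph{From Gaussians to balls.}
Let $x\in A$, $0<r\le1$ and $R\ge1$. Choose $j\ge0$ with $2^{-j}\le r/R<2^{1-j}$. Outside $B_r(x)$ we have $e^{-|\xi-x|^2/2t_j}\le e^{-R^2/4}\,e^{-|\xi-x|^2/4t_j}$. Therefore
\[
\frac1{2H}\le\Theta(x,t_j)\le\Big(\frac{2R}r\Big)^k\mu(B_r(x))+2^{k/2}e^{-R^2/4}\,\Theta(x,2t_j).
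\]
As $\Theta\le C$, the last term is at most $1/(4H)$ for a suitable $R=R(m)$. The lemma follows with $\epsilon=(2R)^{-m}/(4H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
We know that $\haus^k(S)<\infty$. For $k=0$ this means that $S$ is finite, so let $k\ge1$. Among the countable unions of Lipschitz graphs over $k$-planes, choose one that covers the largest possible measure of $S$. Let $F$ be the part of $S$ which it leaves uncovered. Assuming $\haus^k(F)>0$, we find a Lipschitz graph that meets $F$ in positive measure, which is a contradiction.

Let $K=K(m)\ge5$ be a constant to be fixed at the end, and put $\delta\doteq2^{-n}(2K)^{-2}$.

\step{1} \emph{Localization.}
Each $\sigma_x$ is finite, so $\sigma_x((0,s])\to0$ as $s\to0$. Hence there are $\rho_0\in(0,1]$ and a compact set $F'\subset F$ of positive measure with $\sigma_x((0,2\rho_0])\le\delta$ for all $x\in F'$.

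Some closed set $U$ of diameter $\rho\in(0,\rho_0]$ satisfies $\haus^k(F'\cap U)\ge\frac12\rho^k$. Otherwise, summing over coverings of $F'$ would give $\haus^k(F')\le\frac12\haus^k(F')$. Set $E\doteq\rho^{-1}(F'\cap U)$. This set is compact, with $\diam E\le1$ and $\haus^k(E)\ge\frac12$. It is $(k,\delta)$-flat by Lemma~\ref{lem:elementary}(b).

Let $\mu$ be the restriction of $\haus^k$ to $E$, normalized to have mass one. By \eqref{eq:upper}, $\mu(B_r(y))\le Mr^k$ for all $y$ and $r$. By Lemma~\ref{lem:elementary}(a), the approximating planes of $E$ satisfy
\begin{equation}\label{eq:thin}
\dist(\xi,V(x,r))\le\frac r{2K}\qquad\text{whenever }x,\xi\in E\text{ and }|\xi-x|\le r\le1 .
\end{equation}

\step{2} \emph{Stretching.}
Fix $z\in E$, and let $L$ be the linear $k$-plane parallel to $V(z,1)$. Let $\pi$ and $\pi^\perp$ be the orthogonal projections onto $L$ and $L^\perp$, and define
\[
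T\doteq\pi+K\pi^\perp .
\]
By \eqref{eq:thin}, $\diam(\pi^\perp E)\le1/K$, so $\diam(TE)\le2$. Since $K^2\delta\le1$, the set $TE$ is $(k,1)$-flat by Lemma~\ref{lem:elementary}(c). Since $T$ does not decrease distances, the image of $\mu$ under $T$ gives mass at most $Mr^k$ to each ball of radius $r$. So Lemma~\ref{lem:density} applies to this image measure. We get a set $A\subset E$ with $\mu(A)\ge\frac12$ and
\begin{equation}\label{eq:ellipsoid}
\mu\big(\{\xi:|T(\xi-x)|<r\}\big)\ge\epsilon r^k\qquad\text{for all }x\in A,\ 0<r\le1 .
\end{equation}
The essential point is that $\epsilon$ does not depend on $K$.

\step{3} \emph{There are no steep chords.}
We claim that $|\pi^\perp(y-x)|\le|\pi(y-x)|$ for all $x,y\in A$. Suppose this fails for some pair. Put $r\doteq|y-x|\le1$, and let $e$ be the unit vector in the direction of $\pi^\perp(y-x)$. Then $\langle e,y-x\rangle\ge r/\sqrt2$.

Let $P$ be the nearest-point projection onto $V=V(x,r)$, and let $e'$ be the component of $e$ parallel to $V$. By \eqref{eq:thin},
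\[
\langle e',Py-Px\rangle=\langle e,Py-Px\rangle\ge\frac r{\sqrt2}-\frac rK\ge\frac r2 .
\]
As $|Py-Px|\le r$, it follows that $|e'|\ge\frac12$.

Now let $\xi\in E$ satisfy $|T(\xi-x)|<r$. Then $|\xi-x|<r$, and $|\langle e,\xi-x\rangle|\le r/K$ because $e\in L^\perp$. Using \eqref{eq:thin} again,
\[
|P\xi-Px|\le r,\qquad|\langle e',P\xi-Px\rangle|\le\frac{2r}K .
\]
So $P\xi$ lies in a fixed $k$-dimensional disk of radius $r$, within distance $4r/K$ of a fixed $(k-1)$-plane. This region is covered by $CK^{k-1}$ balls of radius $r/K$. Since $|\xi-P\xi|\le r/(2K)$, the doubled balls contain all such points $\xi$. Comparing with \eqref{eq:ellipsoid},
\[
\epsilon r^k\le CK^{k-1}\cdot M\Big(\frac{2r}K\Big)^k\le\frac{CM}K\,r^k .
\]
This is false once we fix $K>CM/\epsilon$, and the claim is proved.

Thus $A$ is the graph of a $1$-Lipschitz function from a subset of $L$ to $L^\perp$. This function has a Lipschitz extension to all of $L$. Hence $\rho A\subset F$ is a set of positive measure contained in a Lipschitz graph, which is the desired contradiction.
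\end{proof}

\end{document}
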